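\documentclass[oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Generic Torelli for quartic fourfolds]{Linear syzygies and the generic Torelli theorem for quartic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We recover every smooth quartic fourfold from the first derivative of its period map, and deduce that a general quartic fourfold is determined by its polarized Hodge structure. The proof applies to quartics of any dimension divisible by four. It therefore removes this series from the list of exceptions in Donagi's generic Torelli theorem.
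\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The generic Torelli problem asks whether the polarized Hodge structure of a general smooth hypersurface of degree $d$ in $\PP^{n+1}$ distinguishes it from all other such hypersurfaces. Donagi's theorem of 1983 gives a positive answer outside a short list of cases. One item on that list is the series of quartics whose dimension is divisible by four, which begins with quartic fourfolds. We settle this item. The main result is theorem \ref{th:main}. It says that \emph{every} smooth quartic of such a dimension is determined by its infinitesimal variation of Hodge structure, and that the period map is generically injective.

Here is the reconstruction for a smooth fourfold
\[
X_f=\{f(x_1,\ldots,x_6)=0\}\subset\PP^5,\qquad \deg f=4 .
\]
Write $S=\C[x_1,\ldots,x_6]$, let $J$ be the ideal generated by the partial derivatives of $f$, and put $R=S/J$. The derivative of the period map contains the bilinear map
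\[
H^1(X_f,T_{X_f})\otimes H^{3,1}(X_f)\to H^{2,2}_{\prim}(X_f)
\]
between spaces of dimensions $90$, $21$ and $141$. By a theorem of Griffiths this is the multiplication $R_4\otimes R_2\to R_6$. From it one obtains the multiplication $R_2\otimes R_2\to R_4$, and hence the space of quadratic relations
\[
K_f=\ker(\Sym^2W\to R_4),\qquad W=R_2=S_2 .
\]
At this stage $W$ is known only as an abstract vector space. To identify its elements with quadratic forms in six variables, one has to find inside $K_f$ the equations of the Veronese variety,
\[
I=\ker(\Sym^2W\to S_4).
\]
They form a subspace of codimension $36$, with $K_f/I=J_4$.

Consider the linear syzygies of order six among the quadrics of $K_f$:
\[
\Syz(K_f)=\ker\bigl(\Lambda^6W\otimes K_f\to\Lambda^5W\otimes\Sym^3W\bigr).
\]
Let $K_f^{\sharp}\subset K_f$ be the span of the quadrics that occur in these syzygies. Its definition uses only the pair $(W,K_f)$. The key identity of the paper is
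\begin{equation}\label{eq:key}
K_f^{\sharp}=I\qquad\text{for every smooth }X_f .
\end{equation}
Once $I$ is known, so is $J_4\subset S_4$, and this subspace determines $f$ up to a linear change of variables.

We now describe the earlier work. The use of the derivative of the period map in Torelli problems goes back to Carlson and Griffiths \cite{CaG}. Donagi \cite{D} proved the generic Torelli theorem for hypersurfaces except for cubic surfaces, where it is false, and for the three series
\[
d\mid n+2;\qquad d=4,\ n\equiv0\!\!\pmod 4;\qquad d=6,\ n\equiv1\!\!\pmod 6 .
\]
Cox and Green \cite{CoG} settled the third series. Voisin settled quintic threefolds in \cite{V1}. In \cite{V3} she treated the first series up to finitely many cases, and the second series in sufficiently large dimension. The latter result does not cover quartic fourfolds.

Our argument follows Donagi's plan. The statements of \S\ref{s:moduli} and \S\ref{s:vhs} are known, and we include short proofs of the forms we need. The passage from derivatives to periods in \S\ref{s:torelli} is the principle of Cox, Donagi and Tu \cite{CDT}. The idea of finding the polynomial structure through Koszul cohomology is, to our recollection, that of Cox and Green, and we claim no novelty for it. It rests on Green's vanishing theorem and on the Green--Lazarsfeld construction of syzygies \cite{Gre}. The difficulty particular to degree four is that the Koszul relations among the partial derivatives of $f$ have degree six, so they produce additional \emph{linear} syzygies of $K_f$. The new step is proposition \ref{pr:vanish}, which shows that they contribute nothing to the syzygies of high order.

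\section{Moduli of quartics and the Jacobian ring.}\label{s:moduli}

This section fixes notation and collects the properties of the Jacobian ring that are used later. Throughout the paper
\[
n=4m,\quad m\ge1,\qquad N=n+2\ge6,\qquad S=\C[x_1,\ldots,x_N],\qquad V=S_1 .
\]
Let $U\subset S_4$ be the Zariski open set of forms $f$ for which $X_f=\{f=0\}\subset\PP^{N-1}$ is smooth. Two such hypersurfaces are projectively equivalent exactly when their equations lie in the same $\GL(V)$-orbit. For $f\in U$ put
\[
f_k=\frac{\partial f}{\partial x_k},\qquad J=J(f)=(f_1,\ldots,f_N),\qquad R=R(f)=S/J .
\]
The cubics $f_1,\ldots,f_N$ form a regular sequence. Note that $J_b=0$ and $R_b=S_b$ for $b\le2$.

\begin{lem}\label{lem:jac}
Let $f\in U$.
\begin{enumerate}
\item If $g_1,\ldots,g_N\in S_b$ and $\sum_k g_kf_k=0$, then all $g_k$ lie in $J_b$. In particular they vanish if $b\le2$.
\item If $r\in R_b$ satisfies $S_a\cdot r=0$, and $a+b\le 2N$, then $r=0$.
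\item Let $b\ne2N-2$, and let $h:V\to R_b$ be a linear map with $x\,h(y)=y\,h(x)$ for all $x,y\in V$. Then there is $c\in R_{b-1}$ with $h(x)=xc$ for all $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The Koszul complex on $f_1,\ldots,f_N$ is a minimal free resolution of $R$ over $S$. This gives (1). Statement (2) follows from Macaulay's theorem that $R_{2N}$ is a line and the pairings $R_b\otimes R_{2N-b}\to R_{2N}$ are perfect (\cite{V2}, chapter 6).

For (3), the map $h$ is a cocycle in the middle term of
\[
R_{b-1}\to V^*\otimes R_b\to\Lambda^2V^*\otimes R_{b+1}.
\]
After tensoring with $\Lambda^NV$, this is the part of the Koszul complex on $x_1,\ldots,x_N$ that computes $\Tor^S_{N-1}(\C,R)$ in degree $N-1+b$. By the resolution above, $\Tor^S_{N-1}(\C,R)$ is concentrated in degree $3(N-1)$. So $h$ is a coboundary unless $b=2N-2$.
\end{proof}

The Lie algebra $\mathfrak{gl}(V)$ acts on $S$ by the derivations $\sum a_{kl}\,x_l\,\partial/\partial x_k$. By lemma \ref{lem:jac}(1), the map
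\begin{equation}\label{eq:orbit}
\mathfrak{gl}(V)\to J(f)_4,\qquad \xi\mapsto\xi f
\end{equation}
is an isomorphism. Thus $R_4$ is the normal space to the orbit of $f$, and its dimension does not depend on $f\in U$. The next statement is Donagi's homogeneous version \cite{D} of the Mather--Yau theorem.

\begin{prop}\label{pr:MY}
If $f,f'\in U$ and $J(f)_4=J(f')_4$, then $f$ and $f'$ lie in the same $\GL(V)$-orbit.
\end{prop}

\begin{proof}
Denote the common subspace by $E$, and put $f^t=f+t(f'-f)$. The set $T=\{t\in\C: f^t\in U\}$ contains $0$ and $1$ and has finite complement. For $t\in T$ we have $\mathfrak{gl}(V)f^t\subset E$. By (\ref{eq:orbit}) both spaces have dimension $N^2$, so they are equal. Euler's formula gives $f'-f\in E$. Hence there is a unique $\xi_t\in\mathfrak{gl}(V)$ with $\xi_tf^t=f'-f$, and it depends holomorphically on $t\in T$.

Choose a smooth path $t(s)$, $0\le s\le1$, from $0$ to $1$ in $T$. Let $g_s\in\GL(V)$ be the solution of $\dot g_s=\dot t(s)\,\xi_{t(s)}\,g_s$ with $g_0=1$. The paths $g_sf$ and $f^{t(s)}$ both solve the linear equation $\dot y=\dot t(s)\,\xi_{t(s)}\,y$ with $y(0)=f$. Therefore $g_1f=f'$.
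\end{proof}

\section{Variation of Hodge structures of quartic hypersurfaces.}\label{s:vhs}

The purpose of this section is to extract the space of quadrics $K_f$ from the Gauss--Manin connection.

The lattices $H_f=H^n(X_f,\Z)_{\prim}$, $f\in U$, form a polarized variation of Hodge structures $\mathcal H$ over $U$. Let $F^\bullet$ be its Hodge filtration. By Griffiths transversality, the Gauss--Manin connection induces a linear map
\[
\delta_f:\ T_fU=S_4\to\Hom\bigl(H_f^{3m,m},\,H_f^{3m-1,m+1}\bigr),
\]
which we call the \emph{symbol} at $f$.

We use the following description, due to Griffiths and Carlson--Griffiths (\cite{Gri}, \cite{CaG}; see also \cite{V2}, chapter 6). Residues of rational forms give isomorphisms $H_f^{n-q,q}\simeq R_{4(q+1)-N}$. Under them, the map $H_f^{n-q,q}\to H_f^{n-q-1,q+1}$ induced by differentiation along $t\in S_4$ is multiplication by $t$, up to a nonzero constant independent of $t$. Since $N=4m+2$, we get
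\[
F^{3m+1}=0,\qquad H_f^{3m,m}\simeq R_2,\qquad H_f^{3m-1,m+1}\simeq R_6 .
\]
Lemma \ref{lem:jac}(2) shows that
\begin{equation}\label{eq:ker}
\ker\delta_f=J(f)_4 .
\end{equation}
So the symbol amounts to the multiplication $R_4\otimes R_2\to R_6$.

Let $f,f'\in U$, and write $R'=R(f')$. We say that $f$ and $f'$ have \emph{isomorphic symbols} if there are linear isomorphisms
\[
\alpha:R_2\to R'_2,\qquad\lambda:R_4\to R'_4,\qquad\beta:R_6\to R'_6
\]
such that
\begin{equation}\label{eq:iso}
\beta(ta)=\lambda(t)\,\alpha(a)\qquad\text{for all }t\in R_4,\ a\in R_2 .
\end{equation}
An isomorphism of infinitesimal variations of Hodge structure gives such a triple. No compatibility with polarizations or lattices is required.

The following is a case of the symmetrizer lemma of \cite{D}, \cite{DG}.

\begin{lem}\label{lem:symm}
Let $f\in U$ and $b\in\{2,4\}$. Suppose that a linear map $g:S_2\to R_b$ satisfies
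\[
a\,g(a')=a'\,g(a)\quad\text{in }R_{b+2}\qquad\text{for all }a,a'\in S_2 .
\]
Then $g$ is multiplication by a unique element of $R_{b-2}$.
\end{lem}

\begin{proof}
Fix $x,y\in V$, and for $z\in V$ put $\varphi(z)=x\,g(yz)-y\,g(xz)\in R_{b+1}$. For $u\in V$ the hypothesis gives
\[
u\,\varphi(z)=yz\,g(ux)-xz\,g(uy)=-z\,\varphi(u).
\]
The trilinear expression $vu\,\varphi(z)$ is therefore symmetric in $(v,u)$ and skew in $(u,z)$, so it is zero. Thus $S_2\cdot\varphi(z)=0$. Since $b+3\le2N$, lemma \ref{lem:jac}(2) gives $\varphi=0$. We have shown that
\[
x\,g(yz)=y\,g(xz)\qquad\text{for all }x,y,z\in V.
\]
As $b<2N-2$, lemma \ref{lem:jac}(3) applies to the map $y\mapsto g(yz)$. It gives $h(z)\in R_{b-1}$ with $g(yz)=y\,h(z)$ for all $y$. By lemma \ref{lem:jac}(2) the element $h(z)$ is unique, so it is linear in $z$. Moreover $y\,h(z)=g(yz)=z\,h(y)$. A second use of lemma \ref{lem:jac}(3) gives $h(z)=zc$ with $c\in R_{b-2}$. Hence $g(yz)=yzc$. The element $c$ is unique by lemma \ref{lem:jac}(2).
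\end{proof}

Put $W=S_2$, and let $P=\Sym W$ be the polynomial ring with $P_1=W$. Let $\pi:P\to S$ be the ring homomorphism that extends the inclusion $W\subset S$. It maps $P_k$ onto $S_{2k}$. Define
\[
I=P_2\cap\ker\pi,\qquad K_f=P_2\cap\pi^{-1}(J(f)_4).
\]
Every $\alpha\in\GL(W)$ extends to an automorphism of $P$, which we denote by the same letter.

\begin{prop}\label{pr:K}
Suppose that $(\alpha,\lambda,\beta)$ is an isomorphism between the symbols of $f$ and $f'$. Regard $\alpha$ as an element of $\GL(W)$, using $R_2=R_2'=W$. Then $\alpha(K_f)=K_{f'}$.
\end{prop}

\begin{proof}
For $c\in W$ define $g_c:W\to R_4'$ by $g_c(\alpha(a))=\lambda(ca)$. By (\ref{eq:iso}),
\[
\alpha(a')\,g_c(\alpha(a))=\beta(caa'),
\]
which is symmetric in $a$ and $a'$. Lemma \ref{lem:symm} with $b=4$ gives a unique $\alpha_1(c)\in W$ such that
\[
\lambda(ca)=\alpha_1(c)\,\alpha(a)\quad\text{in }R'_4\qquad\text{for all }a\in W .
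\]
By uniqueness $\alpha_1$ is linear. The left side is symmetric in $c$ and $a$. Hence $\alpha_1\alpha^{-1}:W\to R_2'$ satisfies the hypothesis of lemma \ref{lem:symm} with $b=2$, and so $\alpha_1=\kappa\alpha$ for some $\kappa\in\C$. We have $\kappa\neq0$, because $\lambda$ is injective and the products $ca$ span $R_4\ne0$. It follows that for every $q\in P_2$
\[
\lambda\bigl(\pi(q)\bmod J(f)\bigr)=\kappa\,\pi(\alpha(q))\bmod J(f').
\]
Therefore $q\in K_f$ if and only if $\alpha(q)\in K_{f'}$.
\end{proof}

\section{Linear syzygies and the Veronese variety.}\label{s:syz}

In this section we prove the identity (\ref{eq:key}). We first show that the syzygies of order $N$ of $K_f$ involve only quadrics from $I$, and then that such syzygies exist.

\subsection{Koszul complexes.}

Let $\Lambda=\bigoplus_p\Lambda^pW$ be the exterior algebra of $W$. On both $\Lambda\otimes P$ and $\Lambda\otimes S$ define
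\[
\partial(w_1\wedge\ldots\wedge w_p\otimes q)=\sum_{i=1}^p(-1)^{i-1}\,w_1\wedge\ldots\wedge\widehat{w_i}\wedge\ldots\wedge w_p\otimes w_iq .
\]
This is an odd derivation with $\partial^2=0$. It is linear over $P$ in the first case and over $S$ in the second. The map $\pi:\Lambda\otimes P\to\Lambda\otimes S$ commutes with $\partial$.

For a subspace $K\subset P_2$ put
\[
\Syz(K)=\{s\in\Lambda^NW\otimes K:\ \partial s=0\},
\]
and let $K^\sharp\subset K$ be the smallest subspace with $\Syz(K)\subset\Lambda^NW\otimes K^\sharp$. Equivalently, $K^\sharp$ is spanned by the contractions of elements of $\Syz(K)$ with linear forms on $\Lambda^NW$. The group $\GL(W)$ acts on $\Lambda\otimes P$ and commutes with $\partial$. Therefore
\begin{equation}\label{eq:natural}
\alpha(K^\sharp)=\alpha(K)^\sharp\qquad\text{for all }\alpha\in\GL(W).
\end{equation}

The complex $\Lambda\otimes S$ has a convenient description by functions. Identify $w_1\wedge\ldots\wedge w_p$ with the function $\det(w_i(\xi_j))$ of $p$ points $\xi_1,\ldots,\xi_p\in\C^N$. Then $\Lambda^pW\otimes S_b$ becomes the space of polynomials $G(\xi_1,\ldots,\xi_p;x)$ that are alternating in the $\xi_j$, homogeneous of degree two in each $\xi_j$, and homogeneous of degree $b$ in $x\in\C^N$. Expanding the determinant along its first column, we find
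\begin{equation}\label{eq:diag}
(\partial G)(\xi_2,\ldots,\xi_p;x)=G(x,\xi_2,\ldots,\xi_p;x).
\end{equation}

The second part of the next lemma is a case of Green's vanishing theorem \cite{Gre}.

\begin{lem}\label{lem:inj}
The differential $\partial$ is injective on $\Lambda^pW\otimes S_0$ for $p\ge1$. It is also injective on $\Lambda^NW\otimes S_1$.
\end{lem}

\begin{proof}
If $G$ does not depend on $x$, then (\ref{eq:diag}) only renames a variable. This proves the first statement.

Let $G\in\Lambda^NW\otimes S_1$ and $\partial G=0$. By (\ref{eq:diag}), the linear form $G(\xi_1,\ldots,\xi_N;\cdot\,)$ vanishes at $\xi_1$. Since $G$ is alternating, this form vanishes at every $\xi_j$. So it is zero whenever $\xi_1,\ldots,\xi_N$ is a basis of $\C^N$. Bases are dense in $(\C^N)^N$, and hence $G=0$.
\end{proof}

\subsection{Vanishing for the Jacobian ideal.}

\begin{prop}\label{pr:vanish}
For every $f\in U$ the map
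\[
\partial:\ \Lambda^NW\otimes J_4\to\Lambda^{N-1}W\otimes S_6
\]
is injective.
\end{prop}

\begin{proof}
Let $G$ lie in the kernel, and write $G=\sum_kG_kf_k$ with $G_k\in\Lambda^NW\otimes S_1$. Then
\[
\sum_k(\partial G_k)\,f_k=0,\qquad\partial G_k\in\Lambda^{N-1}W\otimes S_3 .
\]
Apply lemma \ref{lem:jac}(1) to the coefficients of this relation in a basis of $\Lambda^{N-1}W$. It shows that $\partial G_k\in\Lambda^{N-1}W\otimes J_3$, that is,
\begin{equation}\label{eq:c}
\partial G_k=\sum_lc_{kl}\,f_l,\qquad c_{kl}\in\Lambda^{N-1}W\otimes S_0 .
\end{equation}
Now apply $\partial$ to (\ref{eq:c}). For each $k$ we obtain
\[
\sum_l(\partial c_{kl})\,f_l=0,\qquad\partial c_{kl}\in\Lambda^{N-2}W\otimes S_2 .
\]
The coefficients of this relation have degree two, so lemma \ref{lem:jac}(1) gives $\partial c_{kl}=0$. By the first part of lemma \ref{lem:inj}, all $c_{kl}$ vanish. Then (\ref{eq:c}) says that $\partial G_k=0$. By the second part of lemma \ref{lem:inj}, all $G_k$ vanish.
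\end{proof}

\subsection{A syzygy of the Veronese variety.}

The syzygy below is an explicit instance of the construction of Green and Lazarsfeld (appendix to \cite{Gre}).

\begin{prop}\label{pr:nonvanish}
$\Syz(I)\neq0$.
\end{prop}

\begin{proof}
Write $e_{ij}$ for the monomial $x_ix_j$ regarded as an element of $\Lambda^1W$. Write $y_{ij}$ for the same monomial regarded as an element of $P_1$. Thus $P$ is the polynomial ring in the variables $y_{ij}=y_{ji}$. Put
\[
A=e_{11}\wedge e_{12}\wedge\ldots\wedge e_{1N},\qquad B=e_{22}\wedge e_{23}\wedge e_{24}.
\]
The $N+3$ factors of $A$ and $B$ are distinct elements of the monomial basis of $W$. For $1\le j\le N$, let $A_j$ be $(-1)^{j-1}$ times the product $A$ with the factor $e_{1j}$ omitted. For $2\le i\le4$, let $B_i$ be $(-1)^i$ times the product $B$ with the factor $e_{2i}$ omitted.

In $\Lambda\otimes S$ we have $\partial A=x_1A'$ and $\partial B=x_2B'$, where
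\[
A'=\sum_{j=1}^NA_j\otimes x_j,\qquad B'=\sum_{i=2}^4B_i\otimes x_i .
\]
Since $\partial^2=0$ and $\Lambda\otimes S$ is a free $S$-module, $A'$ and $B'$ are cycles. Hence their product $A'B'\in\Lambda^{N+1}W\otimes S_2$ is a cycle. It is the image under $\pi$ of
\[
\omega=\sum_{j=1}^N\sum_{i=2}^4A_j\wedge B_i\otimes y_{ij}\ \in\ \Lambda^{N+1}W\otimes P_1 .
\]
Put $s=\partial\omega\in\Lambda^NW\otimes P_2$. Then $\partial s=0$ and $\pi(s)=\partial(A'B')=0$. So $s\in\Syz(I)$.

It remains to see that $s\ne0$. In $\Lambda\otimes P$ we have
\[
s=\sum_{i,j}y_{ij}\,\partial(A_j\wedge B_i).
\]
The elements $\partial(A_j\wedge B_i)$ involve only variables of the form $y_{1k}$ and $y_{2k}$. So the variable $y_{33}$ occurs only in the term with $i=j=3$. Its coefficient is $\partial(A_3\wedge B_3)$. This is nonzero, because $A_3\wedge B_3$ is, up to sign, a product of $N+1$ distinct basis vectors of $W$.
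\end{proof}

Putting the two propositions together, we obtain the identity (\ref{eq:key}).

\begin{prop}\label{pr:sharp}
For every $f\in U$ one has $K_f^\sharp=I$.
\end{prop}

\begin{proof}
Let $s\in\Syz(K_f)$. Then $\pi(s)$ is a cycle in $\Lambda^NW\otimes J_4$, so it is zero by proposition \ref{pr:vanish}. Thus $s\in\Lambda^NW\otimes I$. Since $I\subset K_f$, this proves that $\Syz(K_f)=\Syz(I)$, and therefore $K_f^\sharp=I^\sharp$.

The subspace $I^\sharp\subset I$ is nonzero by proposition \ref{pr:nonvanish}. It is stable under $\GL(V)$ by (\ref{eq:natural}). The classical decomposition
\[
\Sym^2(\Sym^2V)=\Sym^4V\oplus\mathbb S_{(2,2)}V
\]
shows that $I$ is the irreducible Schur module $\mathbb S_{(2,2)}V$. Hence $I^\sharp=I$.
\end{proof}

\begin{rem}
One cannot replace $N$ by a smaller order $p$ in the definition of $\Syz$ and keep proposition \ref{pr:vanish}. The construction of $A'$, applied to $e_{11}\wedge\ldots\wedge e_{1,p+1}$, gives a nonzero cycle in $\Lambda^pW\otimes S_1$ for every $p\le N-1$. Its product with $f_1$ is a nonzero cycle in $\Lambda^pW\otimes J_4$.
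\end{rem}

\section{Quartic hypersurfaces and their periods.}\label{s:torelli}

We now recover the equation of a quartic, first from its symbol and then, for a general quartic, from its Hodge structure alone.

\begin{prop}\label{pr:var}
If $f,f'\in U$ have isomorphic symbols, then they lie in the same $\GL(V)$-orbit.
\end{prop}

\begin{proof}
Proposition \ref{pr:K} gives $\alpha\in\GL(W)$ with $\alpha(K_f)=K_{f'}$. By (\ref{eq:natural}) and proposition \ref{pr:sharp},
\[
\alpha(I)=\alpha(K_f^\sharp)=K_{f'}^\sharp=I .
\]
The space $I$ contains the $2\times2$ minors of the symmetric matrix $(y_{ij})$. Its zero locus in the projective space of lines in $W^*$ is therefore the Veronese image of $\PP^{N-1}$. The transpose of $\alpha$ preserves this locus, so it induces an automorphism of $\PP^{N-1}$, which is linear. The Veronese variety is irreducible and spans the ambient space, so a projective transformation is determined by its restriction to it. Hence $\alpha$ is a scalar multiple of $\Sym^2g$ for some $g\in\GL(V)$. After rescaling $g$ we may assume that $\alpha=\Sym^2g$.

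Then $\pi\circ\alpha=g\circ\pi$ on $P$. Since $\pi(K_f)=J(f)_4$, we get
\[
J(f')_4=\pi(\alpha(K_f))=g\bigl(J(f)_4\bigr)=J(gf)_4 .
\]
Proposition \ref{pr:MY} shows that $f'$ and $gf$ lie in the same orbit.
\end{proof}

\begin{lem}\label{lem:sard}
There is a subset $\Sigma\subset U$ of Lebesgue measure zero with the following property. If $f\in U\setminus\Sigma$, $f'\in U$, and the rational Hodge structures $H_f\otimes\Q$ and $H_{f'}\otimes\Q$ are isomorphic, then $f$ and $f'$ have isomorphic symbols.
\end{lem}

\begin{proof}
Cover $U$ by countably many open balls. The local system $\mathcal H$ is constant on each of them. Take two balls $B,B'$ of the cover and an isomorphism $\gamma$ between the corresponding rational vector spaces. There are countably many such triples $(B,B',\gamma)$. For each of them,
\[
Z=\{(f,f')\in B\times B':\ \gamma(F^\bullet_f)=F^\bullet_{f'}\}
\]
is an analytic subset of $B\times B'$. Write it as a countable union of locally closed complex submanifolds. Let $\Sigma$ be the union of the sets of critical values of the first projection, taken over all these submanifolds and all triples. By Sard's theorem $\Sigma$ has measure zero.

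Let $f$ and $f'$ be as in the statement. Then $(f,f')$ lies on one of our submanifolds, say $Y\subset Z$. Since $f\notin\Sigma$, the tangent space $T\subset S_4\times S_4$ of $Y$ at $(f,f')$ projects onto the first factor. Along $Y$ the map $\gamma$ is a flat isomorphism that matches the Hodge filtrations of the two pulled-back variations. It therefore matches their symbols:
\begin{equation}\label{eq:match}
\gamma\circ\delta_f(t)=\delta_{f'}(t')\circ\gamma\qquad\text{for all }(t,t')\in T .
\end{equation}
Here $\gamma$ also denotes the induced isomorphisms of the graded pieces of the Hodge filtrations.

By (\ref{eq:ker}) and (\ref{eq:match}), for $(t,t')\in T$ we have $t\in J(f)_4$ if and only if $t'\in J(f')_4$. So $t\mapsto t'$ defines an injective linear map $\lambda:R(f)_4\to R(f')_4$. The two spaces have the same dimension, so $\lambda$ is an isomorphism. Together with $\gamma$ it gives an isomorphism of the symbols.
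\end{proof}

To replace a set of measure zero by an algebraic one, we use the theorem of Cattani, Deligne and Kaplan (\cite{CDK}, theorem 1.1). Let $\mathcal V$ be an integral variation of Hodge structures of weight zero, with polarization $Q$, over a smooth complex algebraic variety $M$. The theorem says that for each integer $k$ the space
\[
M^{(k)}=\{(z,u):\ z\in M,\ u\in\mathcal V_z\text{ integral of type }(0,0),\ Q(u,u)\le k\}
\]
is an algebraic variety, finite over $M$.

\begin{thm}\label{th:main}
Let $n=4$, or more generally let $n$ be a positive multiple of four. Let $U$ be the space of equations of smooth quartic hypersurfaces in $\PP^{n+1}$.
\begin{enumerate}
\item Any two smooth quartics $X_f$, $X_{f'}$ with isomorphic infinitesimal variations of Hodge structure are projectively equivalent.
\item There is a nonempty Zariski open set $U^\circ\subset U$ with the following property. If $f\in U^\circ$, $f'\in U$, and there is a Hodge isometry
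\[
H^n(X_f,\Z)_{\prim}\simeq H^n(X_{f'},\Z)_{\prim},
\]
then $X_f$ and $X_{f'}$ are projectively equivalent. In particular, the period map on the moduli space $U/\GL(V)$ is generically injective.
\item For $f$ outside a countable union of proper Zariski closed subsets of $U$, the same conclusion holds for every $f'\in U$ such that the rational Hodge structures $H^n(X_f,\Q)_{\prim}$ and $H^n(X_{f'},\Q)_{\prim}$ are isomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from proposition \ref{pr:var}.

For the other parts take $M=U\times U$ and $\mathcal V=\Hom(\pr_1^*\mathcal H,\pr_2^*\mathcal H)$. Polarize $\mathcal V$ by $Q(u,v)=c\operatorname{tr}(u^*v)$. Here $u^*$ is the adjoint of $u$ for the intersection forms, and the positive integer $c$ is chosen so that $Q$ takes integer values.

The condition that $u\otimes\Q$ is invertible is preserved by parallel transport. So it defines a union of connected components of $M^{(k)}$. The image $Z_k\subset U\times U$ of this union is a closed algebraic subset. Let $E\subset U\times U$ be the set of pairs that lie in the same orbit. It is constructible, being the image of $\GL(V)\times U$. Hence
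\[
\Sigma_k=\pr_1(Z_k\setminus E)
\]
is a constructible subset of $U$. By lemma \ref{lem:sard} and proposition \ref{pr:var}, it is contained in $\Sigma$. A constructible set of measure zero is not Zariski dense, so the Zariski closure $\overline{\Sigma}_k$ is a proper subset of $U$.

An integral Hodge isometry $u$ has $Q(u,u)=k_0$, where $k_0=c\cdot\operatorname{rank}\mathcal H$. Thus (2) holds with $U^\circ=U\setminus\overline{\Sigma}_{k_0}$. An isomorphism of rational Hodge structures has a nonzero multiple that is integral. Thus (3) holds for $f$ outside $\bigcup_k\overline{\Sigma}_k$.
\end{proof}

\begin{rem}
Together with \cite{D} and \cite{CoG}, the theorem shows that generic Torelli holds for hypersurfaces of degree $d\ge3$ in $\PP^{n+1}$ whenever $d$ does not divide $n+2$, with the single exception of cubic surfaces. We do not prove that the period map of quartic fourfolds is injective everywhere. Part (1) only says that if two non-isomorphic smooth quartics have the same period point, then the two corresponding branches of the period image have different tangent spaces there.
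\end{rem}

\end{document}
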